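\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathrm i}\newcommand{\ba}{\mathbf a}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diam}{diam}
\let\le\leqslant \let\ge\geqslant \let\epsilon\varepsilon

\title{Coulomb gas on a Jordan domain beyond the determinantal case:\\
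corners, central charge and multiple SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ Coulomb charges at inverse temperature $0<\beta\le2$, confined by a hard wall to a Jordan domain $D$, with partition function $Z_{n,\beta}(D)$. We show that for large $n$ the gas is governed by the conformal field theory of SLE$_\beta$, whose central charge is $c=(6-\beta)(3\beta-8)/(2\beta)$. If $D$ has unit capacity and a piecewise analytic boundary with interior angles $\pi\alpha_p$, then
\[
\lim_{n\to\infty}\frac1{\log n}\log\frac{Z_{n,\beta}(D)}{Z_{n,\beta}(\D)}=\frac c{12}\sum_{p}\Big(\alpha_p+\frac1{\alpha_p}-2\Big).
\]
This extends the corner law that Johansson and Viklund obtained for $\beta=2$, and proves a recent prediction of Li in this range of $\beta$. It follows from a comparison, valid on every quasidisc, between the free energy and $-c/2$ times a log-determinant of the truncated Grunsky operator.

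On an arbitrary Jordan domain we also compute the limits of all joint moments of the squared modulus of the characteristic polynomial at interior points. They are given by an explicit series of Jack polynomials, and are analytic continuations of the rainbow partition functions of multiple SLE$_\beta$. The proofs rest on the asymptotics of the stress tensor of the gas.
\end{abstract}

\section{Introduction and main results}

The free energy of a two-dimensional system with long-range correlations is expected to record the shape of its container, through subleading terms whose coefficients are fixed by conformal field theory. In this paper we prove this for a Coulomb gas over an interval of temperatures.

Let $D$ be a bounded Jordan domain and put $\Delta(z)=\prod_{k<\ell}(z_\ell-z_k)$. The Coulomb gas in $D$ with a hard wall is the probability measure on $D^n$ with density proportional to $|\Delta|^\beta$. Its partition function is
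\begin{equation}
Z_{n,\beta}(D)=\frac1{n!}\int_{D^n}|\Delta(z)|^\beta\prod_{k=1}^nd^2z_k .
\end{equation}
Let $g(w)=r_\infty w+O(1)$ map $\D^*=\{|w|>1\}$ conformally onto the exterior of $D$, where $r_\infty>0$ is the capacity. The part of the free energy that depends on the shape of $D$, and not on its size, is
\[
F_{n,\beta}(D)=\log\frac{Z_{n,\beta}(D)}{r_\infty^{\,2n+\beta n(n-1)/2}\,Z_{n,\beta}(\D)} .
\]

For $\beta=2$ the gas is determinantal. Johansson and Viklund \cite{JV}, building on \cite{TT}, start from the identity
\begin{equation}\label{JV1}
F_{n,2}(D)=\log\det(I-P_nBB^*P_n),
\end{equation}
in which $B$ is the Grunsky operator of $g$ and $P_n$ keeps the first $n$ coordinates. They deduce that $F_{n,2}(D)\to-I^L(\partial D)/12$ for Weil--Petersson boundaries, $I^L$ being the Loewner energy. Let $\mathcal D_m$ be the class of Jordan domains bounded by $m$ analytic arcs that meet at interior angles $\pi\alpha_p$, $0<\alpha_p<2$, $\alpha_p\ne1$. The main theorem of \cite{JV} states that
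\begin{equation}\label{JV2}
\lim_{n\to\infty}\frac{F_{n,2}(D)}{\log n}=-\frac16\sum_{p=1}^m\Big(\alpha_p+\frac1{\alpha_p}-2\Big),\qquad D\in\mathcal D_m .
\end{equation}

No exact formula like \eqref{JV1} is available for other $\beta$. We show that the same determinant still governs the free energy, with a coefficient determined by the \emph{central charge}
\begin{equation}
c=c(\beta)=1-\frac{3(4-\beta)^2}{2\beta}=\frac{(6-\beta)(3\beta-8)}{2\beta}.
\end{equation}
Note that $c(2)=-2$. Write $Sg$ for the Schwarzian derivative. By a \emph{gauge} we mean a function $\epsilon(t)=\min(Ct^\delta,\epsilon_0(t))$ of $t>0$, where $C,\delta>0$ and $\epsilon_0$ is positive, bounded, non-increasing and tends to $0$ at infinity.

\begin{theorem}\label{Thm:Comp}
Let $0<\beta\le2$ and $K\ge1$. There are a gauge $\epsilon$ and an integer $n_0$ such that for every bounded $K$-quasidisc $D$ and all $n\ge n_0$,
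\begin{equation}\label{Comp}
\Big|F_{n,\beta}(D)+\frac c2\log\det(I-P_nBB^*P_n)\Big|\le\int_{1<|w|<2}|Sg(w)|\,\epsilon\big(n(|w|-1)\big)\,d^2w .
\end{equation}
\end{theorem}

For smooth curves the error tends to zero.

\begin{corollary}\label{Cor:Loewner}
Let $0<\beta\le2$ and let $D$ be a bounded quasidisc with $Sg\in L^1(\D^*)$, for instance a domain with $C^{2,\gamma}$ boundary, $\gamma>0$. Then $F_{n,\beta}(D)\to\frac c{24}I^L(\partial D)$.
\end{corollary}

When there are corners the error is $o(\log n)$, and we obtain the corner law.

\begin{theorem}\label{Thm:Corner}
If $0<\beta\le2$ and $D\in\mathcal D_m$, then
\begin{equation}\label{Corner}
\lim_{n\to\infty}\frac{F_{n,\beta}(D)}{\log n}=\frac c{12}\sum_{p=1}^m\Big(\alpha_p+\frac1{\alpha_p}-2\Big).
\end{equation}
\end{theorem}

The number $c(\beta)$ is the central charge of SLE$_\kappa$ with $\kappa=\beta$. The next theorem shows that the connection goes beyond the free energy: SLE partition functions are correlation functions of the gas. Let $Q_n(z)=\prod_\ell(z-z_\ell)$ be the characteristic polynomial and put $h_\beta=(6-\beta)/(2\beta)$. Let $C_\lambda$ be the Jack polynomials in $k$ variables with parameter $\beta/4$, normalized by $\sum_{|\lambda|=m}C_\lambda(x)=(x_1+\dots+x_k)^m$, and set
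\begin{equation}\label{1F0}
{}_1F_0(\tau;x,y)=\sum_\lambda\frac{[\tau]_\lambda}{|\lambda|!}\,\frac{C_\lambda(x)C_\lambda(y)}{C_\lambda(1,\dots,1)},\qquad
[\tau]_\lambda=\prod_{(i,j)\in\lambda}\Big(\tau+j-1-\frac{4(i-1)}\beta\Big).
\end{equation}
The sum is over partitions with at most $k$ parts.

\begin{theorem}\label{Thm:SLE}
Let $0<\beta\le2$ and $k\ge1$. Let $D$ be a bounded Jordan domain and $\varphi:D\to\D$ a conformal map. There are constants $b_n>0$ such that, locally uniformly for $a\in D^k$,
\[
\lim_{n\to\infty}b_n\,|\Delta(a)|^{4/\beta}\,\E\prod_{i=1}^k|Q_n(a_i)|^2=\prod_{i=1}^k|\varphi'(a_i)|^{2h_\beta}\;\Psi\big(\varphi(a_1),\dots,\varphi(a_k)\big),
\]
where
\begin{equation}\label{Psi}
\Psi(x)=|\Delta(x)|^{4/\beta}\prod_{i,j=1}^k|1-x_i\bar x_j|^{2/\beta}\;{}_1F_0\Big(\frac{4(k+1)}\beta-1;\,x,\bar x\Big).
\end{equation}
\end{theorem}

For example, in the disc $\E|Q_n(z)|^2/\E|Q_n(0)|^2\to(1-|z|^2)^{1-6/\beta}$. As a function of the $2k$ points $x_i$ and $1/\bar x_i$, $\Psi$ is a continuation of the pure partition function of $k$ nested SLE$_\beta$ curves; see the end of Section~\ref{Sec:Main}.

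\subsection{Asymptotics of the stress tensor}

The response of $\log Z_{n,\beta}(D)$ to a deformation of $D$ is described by the \emph{stress tensor}
\begin{equation}\label{T0}
T_n(z)=\E\Big[\frac\beta4\sum_{k\ne\ell}\frac1{(z-z_k)(z-z_\ell)}+\sum_k\frac1{(z-z_k)^2}\Big],
\end{equation}
where the expectation is a principal value. This function is holomorphic in $D$. Let $d(z)=\dist(z,\partial D)$, and let $\omega(z)$ be the mass that the equilibrium measure of $\overline D$ gives to the disc $B(z,2d(z))$. Thus $n\omega(z)$ is roughly the number of particles on the part of the wall that faces $z$.

\begin{theorem}\label{Thm:T}
Let $0<\beta\le2$ and $K\ge1$. There are $C,\delta,n_0>0$ and a bounded function $\epsilon_0$ decreasing to $0$ with the following property. For every bounded $K$-quasidisc $D$ with conformal map $\varphi:D\to\D$, every $z\in D$ and all $n\ge n_0$,
\[
d(z)^2\Big|T_n(z)-\frac c{12}S\varphi(z)\Big|\le\epsilon_0\big(n\omega(z)\big),\qquad d(z)^2|T_n(z)|\le C\big(n\omega(z)\big)^\delta .
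\]
\end{theorem}

The uniformity is what makes corners accessible, since a corner contributes equally on each of about $\log n$ scales.

\subsection{Discussion}

For convex polygons and $0<\beta\le4$, formula \eqref{Corner} was predicted by Li \cite{Li}, from a Gaussian approximation of the wall charge and a local pressure approximation of the interior. Its form goes back to Cardy and Peschel \cite{CP}. The limit in Corollary~\ref{Cor:Loewner} also occurs as the Onsager--Machlup functional of the SLE$_\beta$ loop measure \cite{CW}.

For planar gases at fixed $\beta\ne2$, the published free energy expansions that we know of stop at order $n$ \cite{LS,BBNY}. More is known for gases on a smooth curve, where the constant term was derived in \cite{WZ} and proved in \cite{CJ}. It contains the Fekete--Pommerenke energy, which is absent from Corollary~\ref{Cor:Loewner}. The difference comes from a sparse cloud of particles that stays inside the domain at every distance from the wall. For $\beta=2$ such clouds are Bergman processes, see \cite{BGNW}; for their physics see \cite{Sa}.

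Several classical ideas enter the proofs. The formula for $c$ is the one that the Dotsenko--Fateev formalism \cite{DF} assigns to screening charges integrated over an area, and the differential equations behind Theorem~\ref{Thm:SLE} are those of \cite{BPZ}. Ward identities of the kind used in Section~\ref{Sec:Var} appear in \cite{AHM,WZ}. The difficulty is to show that a microscopic wall imposes a conformally invariant boundary condition. We do this by comparison arguments modelled on the theory of Christoffel functions, as in \cite{Lu}. The tool that makes them available for $\beta<2$ is a negative correlation inequality, Proposition~\ref{Prop:Neg}, for which we include a complete proof using stable polynomials. The weaker Lorentzian property of the same polynomials, for points on a line, is used in \cite{Zh}; see also \cite{BHKL}.

\subsection{Conjectures and problems}

Proposition~\ref{Prop:Neg} is false for $\beta>2$, and we prove nothing in that range. Li predicts that \eqref{Corner} persists up to $\beta=4$ and changes form afterwards. We expect the same of the other results.

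\begin{conjecture}
Corollary~\ref{Cor:Loewner} and Theorem~\ref{Thm:SLE} hold for $2<\beta\le4$.
\end{conjecture}

The condition $Sg\in L^1$ is stronger than finiteness of the Loewner energy. We do not know whether Corollary~\ref{Cor:Loewner} holds for all Weil--Petersson curves. Nor does our method give the constant term in the presence of corners.

\subsection{Outline of the paper}

Section~\ref{Sec:Prel} collects facts about quasidiscs and the consequences of negative correlation. Section~\ref{Sec:Var} contains the exact identities for the stress tensor. In Section~\ref{Sec:Main} the main theorems are deduced from two propositions, which are proved in Section~\ref{Sec:Asym}. Section~\ref{Sec:Tech} proves an approximation lemma and the correlation inequality.

\section{Preliminaries}\label{Sec:Prel}

\subsection{Basic definitions and notation}

From now on $0<\beta\le2$. We put
\[
\theta=\frac2\beta,\qquad s=\frac2\beta-\frac12,\qquad\text{so that}\qquad c=1-6\beta s^2,\qquad h_\beta=s+\frac\theta2 .
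\]
Area measure on $D$ is $m_D$, and $\partial,\bar\partial$ are the Wirtinger derivatives. For a simply connected domain $\Omega$, let $r_\Omega$ be the conformal radius, and let $G_\Omega(z,\zeta)=-\log|z-\zeta|+L_\Omega(z,\zeta)$ be the Green function, extended by zero. Thus $L_\Omega(z,z)=\log r_\Omega(z)$.

A bounded $K$-quasidisc $D$ is the image of $\D$ under a $K$-quasiconformal homeomorphism of $\C$. Let $\varrho$ be the density of the hyperbolic metric on either side of $\partial D$. There is a quasiconformal reflection $z\mapsto z^*$ in $\partial D$, smooth off $\partial D$, such that
\begin{equation}\label{refl}
|z-z^*|^2\varrho(z)\varrho(z^*)\le C,\qquad\varrho(z^*)|dz^*|\asymp\varrho(z)|dz|,
\end{equation}
with all constants depending only on $K$, see \cite{EN}. The formula $g(w)=g(1/\bar w)^*$ extends $g$ to a quasiconformal homeomorphism of $\C$. It is therefore quasisymmetric \cite[Ch.~3]{AIM}:
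\begin{equation}\label{qs}
\frac{|g(w)-g(w')|}{|g(w)-g(w'')|}\le C\max(t^\delta,t^{1/\delta}),\qquad t=\frac{|w-w'|}{|w-w''|}.
\end{equation}
In particular $\omega(g(w))\asymp1-|w|$ for $w\in\D$.

The following lemma is a form of Dzyadyk's approximation of the Cauchy kernel \cite{DS}. A short proof is given in Section~\ref{Sec:Tech}. For $b\notin\overline D$ write $G^*_D(b)=\log|g^{-1}(b)|$.

\begin{lemma}\label{Lem:Dz}
Let $D$ be a bounded Jordan domain, $b\notin\overline D$ and $t_b=\min(1,G_D^*(b))$. For every $m\ge1/t_b$ there is a polynomial $R$ of degree at most $m$ such that $|(b-z)R(z)-1|\le C/(mt_b)$ on $D$. The constant $C$ is absolute.
\end{lemma}

\subsection{Negative correlation}

Let $\nu$ be a finite positive measure with compact infinite support. We consider the gas with reference measure $\nu$ and put
\[
Z_n(\nu)=\frac1{n!}\int|\Delta|^\beta d\nu^n,\qquad \nu^z=|\cdot-z|^\beta\nu,\qquad\rho_n(z;\nu)=\frac{Z_{n-1}(\nu^z)}{Z_n(\nu)},\qquad \rho_0=0 .
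\]
The intensity measure of the gas is $\rho_n\nu$. The function $\log\rho_n$ is defined and subharmonic on all of $\C$, and equals $\beta(n-1)\log|z|+O(1)$ at infinity. We write $X(f)=\sum_kf(z_k)$. Covariances of complex variables are bilinear.

\begin{proposition}\label{Prop:Neg}
For all $\nu$, $n$ and $z,w\in\C$ we have $|z-w|^\beta\rho_{n-1}(z;\nu^w)\le\rho_n(z;\nu)$.
\end{proposition}

The proof is in Section~\ref{Sec:Tech}. By the proposition,
\[
\pi_{n,z}=\rho_n(\cdot\,;\nu)\,\nu-\rho_{n-1}(\cdot\,;\nu^z)\,\nu^z
\]
is a \emph{probability} measure. It is the hole that a particle at $z$ makes in the gas. The measure $k_n(dz,d\zeta)=\rho_n(z)\nu(dz)\pi_{n,z}(d\zeta)$ is positive and symmetric, and
\begin{equation}\label{cov}
\Cov\big(X(f),X(\tilde f)\big)=\int f\tilde f\rho_n\,d\nu-\iint f(z)\tilde f(\zeta)\,dk_n=\frac12\iint\big(f(z)-f(\zeta)\big)\big(\tilde f(z)-\tilde f(\zeta)\big)dk_n .
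\end{equation}

\begin{lemma}\label{Lem:Mono}
\emph{(a)} If $R\ne0$ is a polynomial and $k+\deg R\le n$, then $|R(z)|^\beta\rho_k(z;|R|^\beta\nu)\le\rho_n(z;\nu)$.

\emph{(b)} If $\nu\le A\nu'$, then $\rho_n(z;\nu')\le A\rho_n(z;\nu)$.

\emph{(c)} There is $C=C(\beta)$ such that $\rho_n(z;m_D)\le C/d(z)^2$ for $z\in D$.
\end{lemma}

\begin{proof}
Note that $\rho_n(z;A\nu)=\rho_n(z;\nu)/A$. Letting $w\to\infty$ in Proposition~\ref{Prop:Neg} gives $\rho_{n-1}\le\rho_n$. Applying the proposition once for each zero of $R$ then gives (a). For (b) we may take $A=1$. Along $\nu_t=\nu+t(\nu'-\nu)$,
\[
\frac d{dt}\log\rho_n(z;\nu_t)=\int\big(|z-w|^\beta\rho_{n-1}(w;\nu_t^z)-\rho_n(w;\nu_t)\big)\,d(\nu'-\nu)(w)\le0 .
\]
For (c) it suffices, by (b) and scaling, to bound $M=\rho_n(0;m_\D)$. The function $\rho_n(\cdot\,;m_\D)$ is radial and subharmonic, hence at least $M$. For $|z|=2/3$ we have $m_\D^0\ge3^{-\beta}m_{B(z,1/3)}$, so $\rho_{n-1}(z;m_\D^0)\le81M$ by (a) and (b). The maximum principle extends this to $|z|\le2/3$. On that disc the probability measure $\pi_{n,0}$ therefore has density at least $M(1-81|z|^\beta)$, which bounds $M$.
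\end{proof}

\begin{lemma}\label{Lem:SubG}
Suppose that $\nu(B(b,r))=0$. Let $f$ be real and, on the support of $\nu$, $A$-Lipschitz as a function of $r/(z-b)$. Then $\Var X(f)\le CA^2$ and $\log\E e^{X(f)-\E X(f)}\le CA^2$, where $C=C(\beta)$.
\end{lemma}

\begin{proof}
Take $b=0$ and $r=1$. For $|w|=1/2$ put $u_w(z)=\beta\log|(z-w)/(z+w)|$, so that $|u_w|\le\beta\log3$ on the support. If $\tilde\nu=|z+w|^{-\beta}\nu$, then $\nu=\tilde\nu^{-w}$ and $e^{u_w}\nu=\tilde\nu^{w}$. The intensities of these two gases are both obtained from $\rho_{n+1}(\cdot\,;\tilde\nu)\tilde\nu$ by removing a probability measure. Hence the convex function $\Lambda(t)=\log\E e^{tX(u_w)}$ satisfies
\[
\Lambda(1)-\Lambda'(0)\le\Lambda'(1)-\Lambda'(0)\le2\beta\log3 .
\]
The same holds for $u_{-w}=-u_w$, so $\Var X(u_w)\le C$. The first Fourier coefficient of $u_w(z)$ with respect to $\arg w$ is $-\beta/(2z)$. Thus the real and imaginary parts of $X(1/z)$ have bounded variance, and \eqref{cov} with $k_n\ge0$ gives $\Var X(f)\le CA^2$. This applies to all the measures $e^{tf}\nu$, and two integrations in $t$ give the second bound.
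\end{proof}

\section{Variational formula}\label{Sec:Var}

We allow finitely many fixed charges $q_i\ge0$ at points $a_i\in D$, not necessarily distinct, and denote the collection by $\ba$. Let
\begin{equation}\label{W}
\nu=Wm_D,\qquad W(z)=e^{f(z)}\prod_i|z-a_i|^{\beta q_i},\qquad V(z)=\sum_i\frac{q_i}{z-a_i},
\end{equation}
where $f$ is real and continuous. Outside Section~\ref{Sec:Asym} we always take $f=0$. Let $\sigma_n=\rho_nW1_D$ be the density of the intensity measure, and define
\begin{align*}
J_n^\circ(z)&=\int\frac{\sigma_n(\zeta)\,d^2\zeta}{z-\zeta},&J_n&=J_n^\circ+V,\\
\Gamma_n^\circ(z,z')&=-\iint\frac{k_n(d\zeta,d\zeta')}{(z-\zeta)(z'-\zeta')},&\Gamma_n(z,z')&=\Gamma_n^\circ(z,z')+\frac{V(z)-V(z')}{z-z'} .
\end{align*}
Differentiating $Z_{n-1}(\nu^z)$ in $z$ gives
\begin{equation}\label{BGY}
J_n^\circ(z)=\theta\,\partial\log\rho_n(z)+\int\frac{\pi_{n,z}(d\zeta)}{z-\zeta},\qquad z\in\C .
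\end{equation}
For $f=0$, the stress tensor in the presence of the charges is the distribution
\begin{equation}\label{T}
T_n(z)=\frac\beta4\big(J_n(z)^2+\Gamma_n(z,z)\big)-\partial J_n(z),\qquad z\in D\setminus\ba .
\end{equation}
It equals the right side of \eqref{T0} plus $\frac\beta2VJ_n^\circ+\frac\beta4V^2-(1-\frac\beta4)V'$.

\begin{lemma}\label{Lem:Ward}
The stress tensor is holomorphic in $D\setminus\ba$. Let $u$ be holomorphic outside a compact subset of $D$ and bounded at infinity. Suppose that $\partial D$ is analytic and that $\partial D_t$ moves with velocity $u$ at $t=0$, where $D_0=D$. Then
\begin{equation}\label{Ward}
\frac d{dt}\Big|_{t=0}\log Z_n(Wm_{D_t})=-2\re\frac1{2\pi\I}\oint u\,T_n\,dz,
\end{equation}
where the contour runs just inside $\partial D$.
\end{lemma}

\begin{proof}
Let $v$ be smooth, bounded and zero near $\ba$, with $\bar\partial v$ compactly supported in $D$. By the substitution $z_k\mapsto z_k+tv(z_k)$, the derivative at $t=0$ of $\log Z_n(Wm_{(\mathrm{id}+tv)D})$ is twice the real part of
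\[
\E\Big[\sum_k\partial v(z_k)+\frac\beta4\sum_{k\ne\ell}\frac{v(z_k)-v(z_\ell)}{z_k-z_\ell}+\frac\beta2\sum_{k,i}q_i\frac{v(z_k)-v(a_i)}{z_k-a_i}\Big].
\]
Inserting $v(\zeta)=v(\infty)+\frac1\pi\int\bar\partial v(z)(\zeta-z)^{-1}d^2z$ turns this into $-\frac1\pi\int T_n\bar\partial v$. Here the terms $V^2$ and $V'$ contribute nothing, since they are rational, $O(z^{-2})$ at infinity, and have poles only at $\ba$. If $v$ has compact support in $D\setminus\ba$, the derivative vanishes for both $v$ and $\I v$, so $\bar\partial T_n=0$. Taking for $v$ a cut-off of $u$ gives \eqref{Ward}.
\end{proof}

\begin{lemma}\label{Lem:Null}
Suppose that the $a_i$ are distinct and that all $q_i=\theta$. Put $\Psi_n(a)=|\Delta(a)|^{2\theta}Z_n(Wm_D)$. Then
\[
T_n(z)=\frac{h_\beta}{(z-a_i)^2}+\frac{\partial_{a_i}\log\Psi_n}{z-a_i}+\frac\beta4\,\frac{\partial_{a_i}^2\Psi_n}{\Psi_n}+O(z-a_i),
\]
and $\partial_{a_i}\log\Psi_n$ is the value of $J_n(z)-\theta/(z-a_i)$ at $z=a_i$.
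\end{lemma}

\begin{proof}
Let $\mathcal J(z)=\sum_k(z-z_k)^{-1}+\theta\sum_{j\ne i}(z-a_j)^{-1}$ and $M=\E\mathcal J$. Since $\beta\theta=2$, we have $\partial_{a_i}\Psi_n/\Psi_n=M(a_i)$ and $\partial_{a_i}^2\Psi_n/\Psi_n=\E[\mathcal J^2+\mathcal J'](a_i)$. The definition of $T_n$ can be rearranged as
\[
T_n(z)=\frac{h_\beta}{(z-a_i)^2}+\frac{M(z)}{z-a_i}-\partial M(z)+\frac\beta4\E[\mathcal J^2+\mathcal J'](z).
\]
The double poles at the particles cancel in $\mathcal J^2+\mathcal J'$, so the last term is continuous near $a_i$. There $\bar\partial M=\pi\sigma_n$ is Lipschitz, and it vanishes at $a_i$. Hence $M$ is $C^1$ and $(M(z)-M(a_i))/(z-a_i)-\partial M(z)\to0$ as $z\to a_i$.
\end{proof}

\section{Proofs of the main theorems}\label{Sec:Main}

In this section we derive the theorems from two propositions, whose proofs are given in Section~\ref{Sec:Asym}.

Let $D_j$ be bounded Jordan domains and let $n_j\to\infty$. We say that $(D_j,n_j)$ is \emph{admissible with limit} $\Omega\subset\C$ if the following two conditions hold.
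\begin{itemize}
\item There are homeomorphisms $\Phi_j$ of the sphere, converging uniformly to a homeomorphism $\Phi$, such that $D_j=\Phi_j(\D)$ and $\Omega=\Phi(\D)$.
\item There is a point $b\in\C\setminus\overline\Omega$ such that $n_jG^*_{D_j}(b)\to\infty$.
\end{itemize}
The limit may be unbounded, for example a wedge. A constant sequence of domains is admissible. Along an admissible sequence we write $J_n$, $T_n$, etc.\ for the quantities attached to $(D_j,n_j)$.

\begin{proposition}\label{Prop:Limit}
Let $(D_j,n_j)$ be admissible with limit $\Omega$, and fix charges $\ba$ in $\Omega$. Then $J_n^\circ$ converges locally uniformly in $\Omega$, and $T_n$ converges locally uniformly in $\Omega\setminus\ba$. The limits $J_\Omega$ and $T_\Omega$ of $J_n$ and $T_n$ depend only on $\Omega$ and $\ba$. For any conformal map $\varphi:\Omega\to\D$,
\begin{align}
J_\Omega(z;\ba)&=\varphi'(z)\,J_\D(\varphi(z);\varphi(\ba))+s\,\frac{\varphi''(z)}{\varphi'(z)},\label{Jcov}\\
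T_\Omega(z;\ba)&=\varphi'(z)^2\,T_\D(\varphi(z);\varphi(\ba))+\frac c{12}S\varphi(z).\label{Tcov}
\end{align}
For a fixed domain, $J_n^\circ(z)$ is bounded uniformly in $n$ as long as $z$ and the $a_i$ stay in a compact subset.
\end{proposition}

Without charges, \eqref{Tcov} says that $T_\D$ is a quadratic differential invariant under all automorphisms of $\D$. Hence $T_\D=0$ and $T_\Omega=\frac c{12}S\varphi$ in that case. The second proposition deals with points at microscopic distance from the wall.

\begin{proposition}\label{Prop:Micro}
Given $K$ and $N_0$, there are $C,\delta,n_0>0$ with the following property. If $D$ is a bounded $K$-quasidisc without charges, $n\ge n_0$, $z=g(w)\in D$ and $N=n(1-|w|)\le N_0$, then $d(z)^2|T_n(z)|\le CN^\delta$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm:T}]
We have $d^2|S\varphi|\le6$. In view of Proposition~\ref{Prop:Micro}, it is therefore enough to show that $d^2|T_n-\frac c{12}S\varphi|\to0$ along any sequence of $K$-quasidiscs $D_j$ and points $z_j=g_j(w_j)$ with $n_j(1-|w_j|)\to\infty$. This quantity is invariant under affine maps, so we may assume that $z_j=0$, $d(z_j)=1$ and $0\le w_j<1$.

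Put $b_j=g_j(2-w_j)$. By \eqref{qs}, the numbers $|g_j(1)|$, $|b_j|$ and $\dist(b_j,D_j)$ are all comparable to $1$. The maps $\Phi_j(\zeta)=g_j((\zeta+w_j)/(1+w_j\zeta))$ are uniformly quasiconformal, and they send $0,1,2/(1-w_j)$ to $0,g_j(1),b_j$. Both triples are uniformly separated on the sphere. Along a subsequence, $\Phi_j$ therefore converges to a homeomorphism $\Phi$, and $b_j\to b\notin\overline\Omega$, where $\Omega=\Phi(\D)$. Harnack's inequality gives $G^*_{D_j}(b)\asymp\log(2-w_j)$, so the subsequence is admissible. Now $T_n(0)\to\frac c{12}S\varphi(0)$ by Proposition~\ref{Prop:Limit}, and $S\varphi_j(0)\to S\varphi(0)$ by the kernel theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Comp}]
The gauge may change from line to line. Note that $\sup_{t/C\le t'\le Ct}\epsilon(t')$ and $t^{-1}\int_0^t\epsilon$ are dominated by gauges.

The domains $D_r=g(r\D)$, $r>1$, are analytic, and are quasidiscs with a uniform constant. Put
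\[
E(r)=F_{n,\beta}(D_r)+\frac c2F_{n,2}(D_r).
\]
Then $E(\infty)=0$. Since $\partial D$ has zero area, \eqref{JV1} shows that $|E(1+)|$ is the left side of \eqref{Comp}. Let $U_r=T_{n,\beta}+\frac c2T_{n,2}$ be the corresponding combination of stress tensors of $D_r$. Because $c(2)=-2$, the Schwarzian derivatives in Theorem~\ref{Thm:T} cancel, and
\begin{equation}\label{Ur}
|U_r(z)|\le\varrho(z)^2\,\epsilon\big(n(1-r/|w|)\big),\qquad z\in D_r,\quad z^*=g(w).
\end{equation}
Here $\varrho$ and the reflection are those of $D_r$.

With $\log r$ as time, $\partial D_r$ moves with velocity $wg'(w)$. The capacity factor in $F_{n,\beta}$ removes the effect of the dilation field. Lemma~\ref{Lem:Ward} thus gives
\[
rE'(r)=-2\re\frac1{2\pi\I}\oint u\,U_r\,dz,\qquad u(g(w))=wg'(w)-g(w),
\]
where $u$ is holomorphic outside $\overline D$ and bounded at infinity. Differentiating the Schwarzian derivative of $g(e^tw)$ at $t=0$ gives $u'''(g)\,g'^2=w(Sg)'+2Sg$.

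Following Ahlfors and Weill \cite{AW}, we define on $D_r$
\[
\tilde u(z)=u(z^*)+u'(z^*)(z-z^*)+\tfrac12u''(z^*)(z-z^*)^2,\qquad\text{so that}\qquad\bar\partial\tilde u=\tfrac12u'''(z^*)(z-z^*)^2\,\bar\partial z^* .
\]
This function is locally Lipschitz, also where $z^*=\infty$. At distance $d$ from $\partial D_r$ we have $\tilde u-u=O(d^3)$ and $U_r=O(d^{-2})$. Moving the contour to $\partial D_r$ and applying Stokes' theorem, we get $\oint uU_r\,dz=2\I\int_{D_r}U_r\bar\partial\tilde u\,d^2z$. We insert \eqref{Ur}, change variables to $z^*=g(w)$, and use both parts of \eqref{refl}. The result is
\[
|rE'(r)|\le\int_{|w|>r}|w(Sg)'+2Sg|\;\epsilon\big(n(1-r/|w|)\big)\,d^2w .
\]
Integration in $r$ gives
\[
|E(1+)|\le\int_{\D^*}|w(Sg)'+2Sg|\,(|w|-1)\,\epsilon\big(n(1-1/|w|)\big)\,d^2w .
\]
For $|w|<3/2$, Cauchy's estimate bounds $|w(Sg)'+2Sg|(|w|-1)$ by a constant times the mean of $|Sg|$ over $B(w,(|w|-1)/2)$. For $|w|\ge3/2$ we use that $w^4Sg$ is holomorphic at infinity, so that $|w(Sg)'+2Sg|\le C|w|^{-4}\int_{9/8<|\zeta|<4/3}|Sg|\,d^2\zeta$. Fubini's theorem now yields \eqref{Comp}.
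\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Loewner} and Theorem~\ref{Thm:Corner}]
If $Sg\in L^1$, the right side of \eqref{Comp} tends to $0$ by dominated convergence. Also $(|w|^2-1)^2|Sg|^2\le6|Sg|$ is integrable, so $\partial D$ is a Weil--Petersson curve \cite{TT} and $F_{n,2}(D)\to-I^L(\partial D)/12$. This proves the corollary.

A domain $D\in\mathcal D_m$ is a quasidisc. Let $t(w)$ be the distance from $w$ to the preimages of the corners. By reflection in the analytic arcs, as in \cite[Section~5.1]{JV}, $g$ continues univalently to a disc of radius $t(w)/C$ around each $w$ with $1<|w|<2$. Hence $|Sg(w)|\le Ct(w)^{-2}$, and the right side of \eqref{Comp} is at most $C\int_0^n\epsilon(t)\,dt/t=o(\log n)$. The theorem follows from \eqref{JV1} and \eqref{JV2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:SLE}]
We take $k$ charges, all equal to $\theta$.

\emph{Convergence and covariance.} We have $\partial_{a_i}\log\E\prod_j|Q_n(a_j)|^2=J_n^\circ(a_i)$. By Proposition~\ref{Prop:Limit}, this moment, divided by its value at a fixed point of $D^k$, converges locally uniformly to a positive function. With the same normalization, the holomorphic kernels $\E\prod_iQ_n(x_i)\overline{Q_n(\bar y_i)}$ are locally bounded, by the Cauchy--Schwarz inequality. They converge for $y=\bar x$, and hence everywhere with all derivatives. Thus $\Psi_n$, suitably normalized, converges to a function $\Psi_D$, and the derivatives converge at distinct points.

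Since $\theta\varphi'(z)/(\varphi(z)-\varphi(a))=\theta/(z-a)+\theta\varphi''(a)/(2\varphi'(a))+o(1)$ and $s+\theta/2=h_\beta$, Lemma~\ref{Lem:Null} and \eqref{Jcov} give
\begin{equation}\label{Psicov}
\Psi_D(a)=\mathrm{const}\cdot\prod_i|\varphi'(a_i)|^{2h_\beta}\,\Psi_\D(\varphi(a)).
\end{equation}
For $D=\D$ the constant is a character of the group of automorphisms of $\D$, so it equals $1$. It remains to identify $\Psi_\D$.

\emph{The differential equations.} Fix $m\ge2$ and $\eta\in\C$, and let $D_t$ be the interior of the image of $\T$ under $z+t\eta z^{1-m}$. On $\T$ the fields $\eta z^{1-m}$ and $\bar\eta z^{m+1}$ have the same normal component. By Hadamard's variational formula, the Riemann map of $\D$ onto $D_t$ is $z+t\bar\eta z^{m+1}+o(t)$.

Apply \eqref{Ward} to the ratio $\Psi_n(a)/\Psi_n(a')$ in $D_t$. The stress tensors converge uniformly in $t$ to a limit that is continuous in $t$, because Proposition~\ref{Prop:Limit} allows the domain to vary with $n$. We may therefore pass to the limit and compare the result with the derivative of \eqref{Psicov} at $t=0$. As $\eta$ is arbitrary, this shows that the two sides of
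\begin{equation}\label{modes}
\frac1{2\pi\I}\oint z^{1-m}T_\D(z;\ba)\,dz=\sum_j\Big(\bar a_j^{\,m+1}\bar\partial_{a_j}\log\Psi_\D+(m+1)h_\beta\,\bar a_j^{\,m}\Big)
\end{equation}
differ by a constant independent of $a$. When $a$ is multiplied by $e^{\I t}$, both sides are multiplied by $e^{-\I mt}$. So the constant is zero.

By Lemma~\ref{Lem:Null}, $T_\D$ is the sum of explicit polar parts and a function holomorphic in $\D$. The polar parts do not contribute to \eqref{modes}, so \eqref{modes} gives all Taylor coefficients of the holomorphic part. Summing the series,
\[
T_\D(z;\ba)=\sum_j\Big[\frac{h_\beta}{(z-a_j)^2}+\frac{\partial_{a_j}\log\Psi_\D}{z-a_j}+\frac{h_\beta\bar a_j^2(3-2\bar a_jz)}{(1-\bar a_jz)^2}+\frac{\bar a_j^3\,\bar\partial_{a_j}\log\Psi_\D}{1-\bar a_jz}\Big].
\]
We equate the constant term at $z=a_i$ with the one in Lemma~\ref{Lem:Null}, and replace $(a,\bar a)$ by independent variables $(x,y)$. In terms of $\xi=(x_1,\dots,x_k,1/y_1,\dots,1/y_k)$ and $\mathcal Z(\xi)=\prod_jy_j^{2h_\beta}\,\Psi_\D(x,y)$ this reads
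\begin{equation}\label{BPZ}
\frac\beta4\,\partial_i^2\mathcal Z=\sum_{j\ne i}\Big(\frac{h_\beta}{(\xi_i-\xi_j)^2}+\frac{\partial_j}{\xi_i-\xi_j}\Big)\mathcal Z,\qquad1\le i\le k .
\end{equation}

\emph{Solution of the equations.} Write $\Psi_\D=\big(\Delta(x)\Delta(y)\prod_{i,j}(1-x_iy_j)\big)^\theta\mathcal F(x,y)$, normalized by $\mathcal F(0,0)=1$. The function $\mathcal F$ is holomorphic in $\D^k\times\D^k$ and symmetric in each group of variables. By the reflection symmetry of the disc, $\mathcal F(x,y)=\mathcal F(y,x)$. By rotation invariance, $\mathcal F=\sum_m\mathcal F_m$ with $\mathcal F_m$ homogeneous of degree $m$ in each group.

Put $\tau=2\theta(k+1)-1$. Up to a constant, $\mathcal Z=\Delta(\xi)^\theta\tilde{\mathcal F}$ with $\tilde{\mathcal F}=\prod_jy_j^\tau\,\mathcal F$. In \eqref{BPZ} the terms without derivatives of $\tilde{\mathcal F}$ cancel, leaving $\frac\beta4\partial_i^2\tilde{\mathcal F}+\sum_{j\ne i}(\xi_i-\xi_j)^{-1}(\partial_i-\partial_j)\tilde{\mathcal F}=0$. That is,
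\begin{equation}\label{BPZ2}
\Big(\frac\beta4\partial_{x_i}^2+\sum_{j\ne i}\frac{\partial_{x_i}-\partial_{x_j}}{x_i-x_j}\Big)\mathcal F=\sum_j\frac{y_j}{1-x_iy_j}\big(\partial_{x_i}+y_j^2\partial_{y_j}+\tau y_j\big)\mathcal F .
\end{equation}
The M\"obius covariance \eqref{Psicov} implies that $\mathcal Z$ is translation invariant, which means that
\begin{equation}\label{Mob}
\sum_i\partial_{x_i}\mathcal F=\sum_j(y_j^2\partial_{y_j}+\tau y_j)\mathcal F .
\end{equation}
Multiply \eqref{BPZ2} by $x_i^2$, sum over $i$, and add $\sum_ix_i$ times \eqref{Mob}. This gives
\[
\Big(\frac\beta4\mathcal H_x-(k-2)\sum_ix_i\partial_{x_i}\Big)\mathcal F=\sum_{i,j}\frac{x_iy_j}{1-x_iy_j}\big(x_i\partial_{x_i}+y_j\partial_{y_j}+\tau\big)\mathcal F,
\]
where
\[
\mathcal H_x=\sum_ix_i^2\partial_{x_i}^2+\frac8\beta\sum_{i\ne j}\frac{x_i^2\partial_{x_i}}{x_i-x_j}.
\]
The right side is unchanged when $x$ and $y$ are exchanged. Hence
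\begin{equation}\label{kernel}
\mathcal H_x\mathcal F=\mathcal H_y\mathcal F .
\end{equation}

We use the following facts, see \cite{La} and \cite[Section~2]{BF}. The polynomial $C_\lambda$ is an eigenfunction of $\mathcal H$ with eigenvalue $e_\lambda=\sum_i\lambda_i(\lambda_i-1+8(k-i)/\beta)$. Write $C_\lambda^*=C_\lambda/C_\lambda(1,\dots,1)$, and write $\nu\nearrow\lambda$ if $\lambda$ is obtained from $\nu$ by adding one box. There are positive numbers $\binom\lambda\nu$ such that
\[
\sum_i\partial_iC^*_\lambda=\sum_{\nu\nearrow\lambda}\binom\lambda\nu C^*_\nu,\qquad
\sum_j(y_j^2\partial_j+\tau y_j)C_\nu=\frac1{|\nu|+1}\sum_{\lambda:\,\nu\nearrow\lambda}\binom\lambda\nu\frac{[\tau]_\lambda}{[\tau]_\nu}C_\lambda .
\]
It follows that the series \eqref{1F0} satisfies \eqref{Mob} and \eqref{kernel}.

Suppose that it differs from $\mathcal F$, and let $\sum c_{\lambda\mu}C^*_\lambda(x)C_\mu(y)$ be the part of the difference of lowest degree. This degree is at least one. By \eqref{kernel}, $c_{\lambda\mu}=0$ unless $e_\lambda=e_\mu$. By \eqref{Mob}, $\sum_{\lambda:\nu\nearrow\lambda}\binom\lambda\nu c_{\lambda\mu}=0$ for all $\nu$ and $\mu$. Adding a box in row $i$ increases $e_\nu$ by $2\nu_i+8(k-i)/\beta$, which is strictly decreasing in $i$. Each of these sums therefore has at most one nonzero term, and so all $c_{\lambda\mu}$ vanish. This contradiction proves \eqref{Psi}.
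\end{proof}

\begin{rem}
By symmetry and M\"obius covariance, \eqref{BPZ} holds for all $i\le2k$. These are the null-vector equations of multiple SLE$_\beta$. A real configuration $\xi_1<\dots<\xi_{2k}$ can be moved by a M\"obius map so that exactly the first $k$ points lie in $\D$, and thus $\mathcal Z$ defines a covariant solution on such configurations. It satisfies a power-law bound, since \eqref{1F0} has positive coefficients and equals $(1-r^2)^{-k\tau}$ when all $x_i=y_i=r$. By \cite{FK,KP}, the pure partition functions form a basis of the space of such solutions. The coefficient of a link pattern containing the link $\{i,i+1\}$ vanishes if the solution is $o(|\xi_{i+1}-\xi_i|^{-2h_\beta})$ as these points collide. Here $\mathcal Z=O(|\xi_{i+1}-\xi_i|^{\theta})$ for every $i\ne k$. The only pattern that remains is the rainbow, which links $i$ with $2k+1-i$.
\end{rem}

\section{Asymptotics of the stress tensor}\label{Sec:Asym}

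In this section we prove Propositions~\ref{Prop:Limit} and~\ref{Prop:Micro}.

\subsection{Local bounds and proof of Proposition~\ref{Prop:Micro}}

\begin{lemma}\label{Lem:Local}
Let $\nu$ have a bounded density, which is at most $A$ on $B(0,4)$ and vanishes on some disc of radius $1/A$ contained in $B(0,A)$. Suppose that $\rho_n\le A$ on $B(0,4)$ and that $\rho_n(0)\ge1/A$. Then $\nabla\log\rho_n$ is bounded on $B(0,1)$, $J_n^\circ$ is bounded in $C^{1/2}(B(0,1))$, and $\Gamma_n^\circ$ is bounded in $C^{1/2}(B(0,1)^2)$. The bounds depend only on $A$ and $\beta$.
\end{lemma}

\begin{proof}
Every $\pi_{n,\zeta}$ is a probability measure with density at most $A^2$ on $B(0,4)$. Hence
\begin{equation}\label{hole}
\int\frac{\pi_{n,\zeta}(d\zeta')}{|z-\zeta'|}\le C,\qquad|z|\le7/2 .
\end{equation}
The subharmonic function $\log\rho_n$ is bounded above on $B(0,4)$ and below at $0$, so its gradient is bounded in $L^1(B(0,7/2))$. By \eqref{BGY} and \eqref{hole} the same is true of $J_n^\circ$. Since $\bar\partial J_n^\circ=\pi\sigma_n$ is bounded, $J_n^\circ$ is bounded in $C^{1/2}(B(0,3))$. Then \eqref{BGY} bounds $\nabla\log\rho_n$.

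Let $|z|,|z'|\le2$. Let $\chi$ be a smooth cut-off, equal to $1$ on $B(0,3)$ and supported in $B(0,7/2)$, and use $\chi$ and $1-\chi$ to split both kernels in $\Gamma_n^\circ$. The terms containing a factor $\chi$ are bounded by \eqref{hole}. Put $f_z(\zeta)=(1-\chi(\zeta))/(z-\zeta)$. By \eqref{cov}, the remaining term is
\[
\Cov\big(X(f_z),X(f_{z'})\big)-\int f_zf_{z'}\sigma_n\,d^2\zeta .
\]
The covariance is bounded by Lemma~\ref{Lem:SubG}. Up to sign, the integral is a difference quotient of $\int(1-\chi)^2\sigma_n(z-\zeta)^{-1}d^2\zeta$. This function is holomorphic in $B(0,3)$, and it is bounded there because it differs from $J_n^\circ$ by a bounded amount. So $\Gamma_n^\circ$ is bounded. Finally, $\bar\partial_z\Gamma_n^\circ=-\pi\sigma_n(z)\int(z'-\zeta)^{-1}\pi_{n,z}(d\zeta)$ is bounded, and likewise in $z'$. This gives the H\"older bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Micro}]
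Let $\ell(w)=\diam g(B(w,1/n))$. Near the wall this is the local spacing of the particles. By \eqref{qs},
\begin{equation}\label{ell}
|\log\ell(w)-\log\ell(w')|\le C\log(2+n|w-w'|).
\end{equation}
Let $M$ be the maximum of $\rho_n(g(w))\ell(w)^2$ over $\overline\D$, attained at $w_0$. The function $\log\rho_n(g(w))-\beta(n-1)\log|w|$ is bounded and subharmonic in $\D^*$, so it lies below the Poisson integral of its boundary values. Together with \eqref{ell} this gives, for every fixed $A$,
\begin{equation}\label{BW}
\rho_n(g(w))\,\ell(w)^2\le C_AM,\qquad|w|\le1+A/n .
\end{equation}
By \eqref{qs} and Lemma~\ref{Lem:Mono}(c), a disc $B$ of radius $C\ell(w_0)$ centered at $g(w_0)$ contains a disc of comparable size on which $\rho_n\ell(w_0)^2\le C$. Moreover $B\subset g(B(w_0,A/n))$ for a fixed $A$, so $\rho_n\ell(w_0)^2\le CM$ on $B$. The sub-mean value inequality on $B$ gives $\log M\le\gamma\log C+(1-\gamma)\log(CM)$ with $\gamma=\gamma(K)>0$. Hence $M\le C$.

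Now let $z=g(w)$ be as in the statement and write $\ell=\ell(w)$. Fix an integer $p\ge3/\beta$, and put $b=g((1+A/n)w/|w|)$ with $A$ a large constant. Then $\dist(b,D)\asymp|b-z|\asymp\ell$. Lemma~\ref{Lem:Dz} provides a polynomial $R$ of degree at most $(n-1)/p$ with $|R(\zeta)|\asymp|b-\zeta|^{-1}$ on $D$. By Lemma~\ref{Lem:Mono}(a) with $k=1$,
\[
\rho_n(z)\ge|R(z)|^{\beta p}\Big/\int_D|R|^{\beta p}\,d^2\zeta\ge\frac1{C\ell^{2}}.
\]
In view of \eqref{BW}, Lemma~\ref{Lem:Local} applies around $z$ after rescaling by $\ell$. Thus $|J_n|\le C/\ell$ and $|\Gamma_n|\le C/\ell^2$ within distance $\ell$ of $z$. By \eqref{qs}, $d(z)\le CN^\delta\ell$. Since $T_n$ is holomorphic, we can compute $T_n(z)$ by integrating \eqref{T} against a radial bump function of radius comparable to $d(z)$. This gives $|T_n(z)|\le C/(\ell\,d(z))$, and the claim follows.
\end{proof}

\subsection{The limiting intensity}

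We now allow a nonzero $f$ in \eqref{W}. By Lemma~\ref{Lem:Mono}(b) and (c), $\log\rho_n(z)\le C+C\log^+(1/\dist(z,\ba))$ on compact subsets of the domain. The sub-mean value inequality then shows that $\rho_n$ is bounded on compact subsets. The bound is uniform in $n$, along admissible sequences, and for $\ba$ in a compact set. For a fixed domain we also have $\rho_n\ge\rho_1=1/\nu(\C)$. So Lemma~\ref{Lem:Local} applies, and this proves the last statement of Proposition~\ref{Prop:Limit}.

If $D$ has analytic boundary, let $\sigma_D(z;f,\ba)$ be the limit of the increasing sequence $\sigma_n(z)$.

\begin{lemma}\label{Lem:Conf}
\emph{(a)} The function $\sigma_D$ does not change if a function $h\in C(\overline D)$, harmonic in $D$, is added to $f$.

\emph{(b)} The function $\sigma_\D/W$ is positive and jointly continuous in $z$, $\ba$ and $f\in C(\overline\D)$.

\emph{(c)} If $\varphi:D\to\D$ is conformal, then
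\begin{equation}\label{sigma}
\sigma_D(z;f,\ba)=|\varphi'(z)|^2\,\sigma_\D\big(\varphi(z);f\circ\varphi^{-1},\varphi(\ba)\big).
\end{equation}
\end{lemma}

\begin{proof}
(a) By Walsh's theorem, $h$ is a uniform limit of harmonic polynomials. Hence $e^h$ is a uniform limit of functions $|R|^\beta$ with $R$ a polynomial. Lemma~\ref{Lem:Mono}(a) and (b) give $\sigma_D(z;f+h,\ba)\le\sigma_D(z;f,\ba)$, and replacing $h$ by $-h$ gives equality.

(b) Continuity in $f$ follows from Lemma~\ref{Lem:Mono}(b), and continuity in $z$ from Lemma~\ref{Lem:Local}. The derivative $\partial_{a_i}\log\rho_n(z)=-\frac{\beta q_i}2\int(a_i-\zeta)^{-1}\pi_{n,z}(d\zeta)$ is bounded by \eqref{hole}.

(c) The map $\psi=\varphi^{-1}$ is univalent in a neighborhood of $\overline\D$. Let $\psi_t(\zeta)=(\psi(t\zeta)-\psi(0))/t$ for $0\le t\le1$, so that $\psi_0$ is linear. Fix $f$ and $\ba$ on $\overline\D$, transport them to $\psi_t(\D)$, and let $\mathbb P_t$ be the law of the resulting gas, written in the coordinate $\zeta$. Let $\mathbb P_t^h$ be the same law with an additional harmonic weight $e^h$. By (a), the intensity of $\mathbb P_t^h$ increases with $n$ to a limit $\sigma^t$ that does not depend on $h$. It suffices to show that $\sigma^t\le\sigma^{t'}$ whenever $|t-t'|$ is small enough.

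The density of $\mathbb P_t$ with respect to $\mathbb P_0$ is a harmonic weight times
\[
\exp\Big(\frac\beta2\sum_{k,\ell}\log\Big|\frac{\psi_t(\zeta_k)-\psi_t(\zeta_\ell)}{\zeta_k-\zeta_\ell}\Big|\Big).
\]
Put $x_j=X(\zeta^j)-\E_tX(\zeta^j)$. Expanding the logarithm in a double power series, we find that
\[
\frac{d\mathbb P_t}{d\mathbb P_{t'}}\propto e^{X(h)+\mathcal Q},\qquad\mathcal Q=\re\sum_{j,l\ge1}\gamma_{jl}x_jx_l,\qquad|\gamma_{jl}|\le\eta\vartheta^{j+l}.
\]
Here $h$ is harmonic near $\overline\D$ and depends on $n$, the number $\vartheta<1$ is fixed, and $\eta\to0$ as $|t-t'|\to0$. Let $Y=\eta(1-\vartheta)^{-1}\sum_j\vartheta^j|x_j|^2$, so that $|\mathcal Q|\le Y$. Let $\tilde{\mathbb P}$ be the probability measure proportional to $e^Y\mathbb P_t$.

Both $Y$ and $Y+\mathcal Q$ are nonnegative quadratic forms bounded by $2Y$. The exponential of such a form is an average of $\exp(X(H)-\E_tX(H))$ over a centered Gaussian function $H$, harmonic near $\overline\D$, whose law does not depend on $n$. Applying this to $Y+\mathcal Q$ shows that $\tilde{\mathbb P}$ is a mixture of laws $\mathbb P_{t'}^{h+H}$. Its intensity is therefore at most $\sigma^{t'}$.

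Applying it to $Y$ shows that $\tilde{\mathbb P}$ is also a mixture of laws $\mathbb P_t^H$, in which the Gaussian law of $H$ is weighted by $M_n(H)=\E_t\exp(X(H)-\E_tX(H))\ge1$. The Gaussian mean of $M_n^2$ is at most $\E_te^{4Y}$. By Lemma~\ref{Lem:SubG} the variables $x_j/j$ are uniformly sub-Gaussian, so Jensen's inequality gives $\E_te^{4Y}\le C$ when $\eta$ is small. For each $H$, the intensity of $\mathbb P_t^H$ increases to $\sigma^t$. By the Cauchy--Schwarz inequality and dominated convergence, the intensity of $\tilde{\mathbb P}$ tends to $\sigma^t$ as well. Hence $\sigma^t\le\sigma^{t'}$.
\end{proof}

For an arbitrary Jordan domain $\Omega\subset\C$ on the sphere we \emph{define} $\sigma_\Omega$ by \eqref{sigma}. For the rest of the section, $(D_j,n_j)$ is admissible with limit $\Omega$, and $f$ is continuous on the sphere.

\begin{lemma}\label{Lem:Dens}
For every $z\in\Omega$ we have $\sigma_n(z)\to\sigma_\Omega(z;f,\ba)$.
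\end{lemma}

\begin{proof}
For $r<1$, the domain $D_j$ eventually contains $\varphi^{-1}(r\D)$. By Lemma~\ref{Lem:Mono}(b), $\limsup\sigma_n(z)\le\sigma_{\varphi^{-1}(r\D)}(z)$. As $r\to1$ this tends to $\sigma_\Omega(z)$, by Lemma~\ref{Lem:Conf}.

For the lower bound, fix a positive integer $m$ such that $p=\beta(m+1-\sum q_i)-4\ge0$, and fix $k$. Lemma~\ref{Lem:Dz} gives polynomials $R_j$ of degree at most $(n_j-k)/(k+m)$ such that $(b-z)R_j\to1$ uniformly on $D_j$. Apply Lemma~\ref{Lem:Mono}(a) with $R_j^{k+m}$, and then (b). Up to a factor $1+o(1)$, $\sigma_n$ is at least the intensity of $k$ particles with reference measure $|z-b|^{-\beta(k+m)}Wm_{D_j}$.

The map $\zeta=\iota(z)=1/(z-b)$ sends this gas to the gas of $k$ particles in $\iota(D_j)$ with weight $|\zeta|^p\tilde W$, where $\tilde W$ is formed from $f\circ\iota^{-1}$ and $\iota(\ba)$. Let $\Omega^+$ be bounded by an exterior equipotential of $\iota(\overline\Omega)$ that does not pass through $0$. Eventually $\iota(D_j)\subset\Omega^+$, and enlarging the domain to $\Omega^+$ decreases the intensity at $\iota(z)$. Now let $k\to\infty$. By Lemma~\ref{Lem:Conf}(a) we may replace $|\zeta|^p$ by $\exp(-pG_{\Omega^+}(\zeta,0))\le1$. Lemma~\ref{Lem:Mono}(b) then gives
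\[
\liminf\sigma_n(z)\ge|\iota'(z)|^2\,e^{-pG_{\Omega^+}(\iota(z),0)}\,\sigma_{\Omega^+}\big(\iota(z);f\circ\iota^{-1},\iota(\ba)\big).
\]
As $\Omega^+$ shrinks, its Riemann map converges uniformly on $\overline\D$ to that of $\iota(\Omega)$, by Rad\'o's theorem \cite[Ch.~2]{Po}. Since $0\notin\iota(\Omega)$, the Green function tends to $0$. By Lemma~\ref{Lem:Conf} the right side tends to $\sigma_\Omega(z)$.
\end{proof}

The next lemma says that a particle is perfectly screened by its hole.

\begin{lemma}\label{Lem:Screen}
Let $z\in\Omega\setminus\ba$, and let $h$ be continuous on the sphere and harmonic in $\Omega$. Then $\int h\,d\pi_{n,z}\to h(z)$.
\end{lemma}

\begin{proof}
The $\pi_{n,z}$ are probability measures, and they are eventually supported in any given neighborhood of $\overline\Omega$. By Walsh's theorem for $\iota(\Omega)$, we may thus assume that $h$ is real and smooth on the sphere. By Lemmas~\ref{Lem:Dens} and~\ref{Lem:Conf}(a), the functions $t\mapsto\log\sigma_n(z;f+th,\ba)$ converge pointwise to a constant. Their second derivatives are differences of two variances of $X(h)$, which are bounded by Lemma~\ref{Lem:SubG}. So their derivatives at $t=0$, which equal $h(z)-\int h\,d\pi_{n,z}$, tend to zero.
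\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Limit}}

By Lemma~\ref{Lem:Dens}, Lemma~\ref{Lem:Local} applies, after rescaling, in a neighborhood of each point of $\Omega$. Hence $\log\rho_n$ and $J_n^\circ$ are locally bounded and equicontinuous, and so is $\Gamma_n^\circ$ near the diagonal. It is therefore enough to find their limits as distributions.

\emph{The mean field.} In \eqref{BGY}, write
\begin{equation}\label{split}
\frac1{z-\zeta}=-2\partial_zG_\Omega(z,\zeta)+2\partial_zL_\Omega(z,\zeta).
\end{equation}
The second term is continuous on the sphere and harmonic in $\Omega$ as a function of $\zeta$. By Lemma~\ref{Lem:Screen} it contributes $\partial\log r_\Omega(z)$ in the limit. The first term tends to zero at $\partial\Omega$ and vanishes outside $\Omega$. Inside $\Omega$ the density of $\pi_{n,z}$ converges, locally boundedly, to $\sigma_\Omega-\sigma_\Omega^z$, where $\sigma^z_\Omega$ has an additional unit charge at $z$.

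Let $\mathcal Pf$ be the harmonic extension of $f|_{\partial\Omega}$ to $\Omega$, and put $f_0=f-\mathcal Pf$. We conclude that $J_n$ converges to
\begin{equation}\label{Jlim}
J_\Omega=A_\Omega(\cdot\,;f_0,\ba)-2s\,\partial\log r_\Omega-\theta\,\partial\mathcal Pf,
\end{equation}
where
\[
A_\Omega(z;f_0,\ba)=\theta\,\partial\log\big(r_\Omega^2e^{-f_0}\sigma_\Omega\big)(z)-2\int_\Omega\partial_zG_\Omega(z,\zeta)\,(\sigma_\Omega-\sigma^z_\Omega)(\zeta)\,d^2\zeta .
\]
By Lemma~\ref{Lem:Conf}, $A_\Omega$ depends on $f$ only through $f_0$, and the form $A_\Omega\,dz$ is conformally invariant. For $f=0$, the relation $r_\Omega=(r_\D\circ\varphi)/|\varphi'|$ gives \eqref{Jcov}.

\emph{The covariance of the field.} For $\psi\in C_c^\infty(\Omega)$ let $f_\psi(\zeta)=\int\psi(z)(z-\zeta)^{-1}d^2z$, a smooth function on the sphere. In the gas with $f=0$, formula \eqref{cov} gives
\[
\Cov\big(X(f_\psi),X(f_{\tilde\psi})\big)=\iint\psi(z)\tilde\psi(z')\,\mathcal C_n(z,z'),\qquad\mathcal C_n(z,z')=\Gamma_n(z,z')-\frac{J_n(z)-J_n(z')}{z-z'} .
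\]
For smooth real $f$, $\Cov(X(f_\psi),X(f))$ is the derivative at $t=0$ of $\int\psi J_n$, computed with the weight $e^{tf}$. The second derivative is a third cumulant, which is bounded by Lemma~\ref{Lem:SubG}. So the covariance converges, and its limit is obtained by differentiating \eqref{Jlim}.

Apply this to the real and imaginary parts of $f=f_{\tilde\psi}$. By \eqref{split},
\[
f_0=-2\int\tilde\psi(z')\,\partial_{z'}G_\Omega(z',\cdot)\,d^2z',\qquad\mathcal Pf=2\int\tilde\psi(z')\,\partial_{z'}L_\Omega(z',\cdot)\,d^2z' .
\]
Both $G_\Omega$ and $A_\Omega\,dz$ are conformally invariant. It follows that $\mathcal C_n$ has a limit $\mathcal C_\Omega$, and that $(\mathcal C_\Omega+2\theta\,\partial_z\partial_{z'}L_\Omega)\,dz\,dz'$ is conformally invariant. Therefore
\[
\mathcal C_\Omega(z,z')=\varphi'(z)\varphi'(z')\,\mathcal C_\D(\varphi(z),\varphi(z'))+\theta\,\partial_z\partial_{z'}\log\frac{\varphi(z)-\varphi(z')}{z-z'} .
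\]

\emph{The stress tensor.} We now know that $\Gamma_n$ converges uniformly near the diagonal, away from $\ba$. Hence $T_n$ converges as a distribution and, being holomorphic, locally uniformly. Let $z'\to z$ in the last formula, using \eqref{Jcov} and the continuity of $J_\D$. With $N=\varphi''/\varphi'$ we obtain, on the diagonal,
\[
\Gamma_\Omega=\varphi'^2\,\Gamma_\D\circ\varphi+\frac\theta6S\varphi+\varphi''\,J_\D\circ\varphi+sN' .
\]
Insert this and \eqref{Jcov} into \eqref{T}. The coefficient of $\varphi''\,J_\D\circ\varphi$ is $\frac\beta4(2s+1)-1=0$. Since $1-\beta/4=\beta s/2$ and $S\varphi=N'-N^2/2$, what remains is
\[
T_\Omega-\varphi'^2\,T_\D\circ\varphi=\frac1{12}S\varphi+\frac{\beta s^2}4N^2-\frac{\beta s^2}2N'=\frac{1-6\beta s^2}{12}\,S\varphi .
\]
This is \eqref{Tcov}, and the proof is complete.\qed

\section{Proofs of technical lemmas}\label{Sec:Tech}

\begin{proof}[Proof of Lemma~\ref{Lem:Dz}]
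Let $b=g(w_0)$. For $z\in D$ put $\Phi_z(w)=wg'(w)/(g(w)-z)$. The coefficient of $w^{-l}$ in $\Phi_z$ is the Faber polynomial of degree $l$, evaluated at $z$. In terms of $\zeta=1/w$ we have $\Phi_z=\zeta f'(\zeta)/f(\zeta)$, where $f(\zeta)=1/(g(1/\zeta)-z)$ is univalent in $\D$. By the Koebe distortion theorems, $\log\Phi_z$ is Lipschitz for the hyperbolic metric, with an absolute constant. Thus
\[
|\Phi_z(w_0e^{\I t})/\Phi_z(w_0)-1|\le(1+|t|/t_b)^{C_0}-1,\qquad|t|\le\pi .
\]
Let $\mathcal K$ be a Jackson kernel of degree at most $m$, with integral $1$ and $0\le\mathcal K(t)\le Cm(1+m|t|)^{-C_0-3}$. Then $R(z)=(w_0g'(w_0))^{-1}\int\mathcal K(t)\Phi_z(w_0e^{\I t})\,dt$ is a polynomial of degree at most $m$, and it satisfies the stated bound.
\end{proof}

We turn to the correlation inequality. The idea is that a gas with $\beta<2$ is a gas with $\beta=2$ in a dielectric medium, and that such a medium can be built from particles of the same gas.

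\begin{proof}[Proof of Proposition~\ref{Prop:Neg}]
A polynomial is \emph{stable} if it has no zeros with all variables in the upper half-plane. The following operations take a stable polynomial to a stable polynomial or to zero \cite[Section~2]{Wag}: passing to a limit, rescaling the variables by positive numbers, setting a variable equal to $0$, and differentiating in a direction with nonnegative components.

Fix distinct points $w_1,\dots,w_N$, and let $S$ run over their subsets of size $n$. We call a family $(c_S)$ stable if $P(x)=\sum_Sc_S\prod_{j\in S}x_j$ is stable. We will prove that
\begin{equation}\label{stable}
c_S=|\Delta(S)|^\beta\quad\text{is stable.}
\end{equation}
This suffices. Indeed, a real stable multiaffine polynomial satisfies $P\,\partial_1\partial_2P\le\partial_1P\,\partial_2P$ on $\R^N$ \cite{Br}. Taking $w_1=z$, $w_2=w$ and $x_1=x_2=0$ gives the proposition for $\nu=\sum_jx_j\delta_{w_j}$, and the general case follows by weak approximation.

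For $\beta=2$ we have $P=\det\sum_jx_jv_jv_j^*$ with $v_j=(1,w_j,\dots,w_j^{n-1})^t$, and this is stable. Below we discard, without comment, positive factors of the form $C\prod_{j\in S}t_j$.

\emph{Step 1: conducting discs.} Let $\mathcal A$ be a finite union of disjoint closed discs $B_l$, with centers $o_l$, that contain none of the $w_j$. Add finitely many points on each circle $\partial B_l$. In the stable polynomial for $\beta=2$, differentiate $L$ times in a positive direction in the variables of each circle, and then set these variables to zero. Passing to the limit in Riemann sums, we see that the family
\[
\int|\Delta(S\cup u)|^2\prod_l\prod_{u_i\in\partial B_l}\Big(\prod_{l'\ne l}|u_i-o_{l'}|^{-2L}\,|du_i|\Big)
\]
is stable, where the integral is over configurations $u$ with exactly $L$ points on each circle.

Write $\langle\mu,\mu'\rangle=-\iint\log|z-z'|\,d\mu\,d\mu'$ and $\mu_S=\sum_{j\in S}\delta_{w_j}$. Outside $B_l$, the uniform probability measure on $\partial B_l$ has the same potential as $\delta_{o_l}$. The family is therefore equal to
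\begin{equation}\label{CUE}
|\Delta(S)|^2\;\E\exp\big(-2\langle\mu_S,\xi\rangle-\mathcal Q(\xi)\big),\qquad\xi=\sum_l\xi_l,\quad\mathcal Q(\xi)=\sum_{l\ne l'}\langle\xi_l,\xi_{l'}\rangle,
\end{equation}
where the $\xi_l$ are the centered counting measures of independent circular unitary ensembles of size $L$ on the circles.

By the strong Szeg\H o theorem, as $L\to\infty$ the normalized Fourier coefficients $\hat\xi_l(m)/\sqrt m$, $m\ge1$, converge to independent standard complex Gaussians. Moreover, the exponential moments of real linear statistics increase to their Gaussian limits \cite[Chs.~2 and~6]{Si}. The limit law has formal density $\exp(-\|\xi\|^2)$, where $\|\xi\|^2=\sum_l\langle\xi_l,\xi_l\rangle$.

We check uniform integrability in \eqref{CUE}. The coefficients of $\mathcal Q$ decay exponentially, and $\|\xi\|^2+\mathcal Q(\xi)=\langle\xi,\xi\rangle>0$ for $\xi\ne0$. By compactness, $-\mathcal Q\le(1-\eta)\|\cdot\|^2$ for some $\eta>0$. Take the negative part of a large finite block of $\mathcal Q$, and add a small diagonal form with exponentially decaying entries. This gives a nonnegative trace class form $\mathcal Q'$ with $-\mathcal Q\le\mathcal Q'\le(1-\eta/2)\|\cdot\|^2$. Since $e^{p\mathcal Q'}$ is a Gaussian average of exponentials of linear statistics, the $p$-th moment of the exponential in \eqref{CUE} is bounded by a Gaussian integral, which is finite for $p>1$ close to $1$.

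We may thus let $L\to\infty$ and complete the square. We find that $|\Delta(S)|^2e^{\mathcal E(S)}$ is stable, where $\mathcal E(S)$ is the supremum of $-2\langle\mu_S,\xi\rangle-\langle\xi,\xi\rangle$ over charge distributions $\xi$ on the circles that are neutral on each of them.

Such distributions have the form $\xi=-\operatorname{div}p/(2\pi)$ with $p\in L^2(\mathcal A;\R^2)$. Conversely, for any such $p$, sweeping $\operatorname{div}p$ to the circles lowers its energy and preserves its pairing with $\mu_S$. Let $\Pi$ be the orthogonal projection of $L^2(\C;\R^2)$ onto gradient fields, and put $E_j=\nabla\log|\cdot-w_j|$ and $E=\sum_{j\in S}E_j$. Then
\begin{equation}\label{pol}
2\pi\,\mathcal E(S)=\sup_{p\in L^2(\mathcal A)}\big[2(E,p)-\|\Pi p\|^2\big].
\end{equation}

\emph{Step 2: homogenization.} This step is the classical homogenization of perfectly conducting inclusions \cite{JKO}. Let $B$ be the disc of radius $r<1/2$ centered at $0$ in the torus $\R^2/\Z^2$. For $i=1,2$, let $\chi_i$ minimize the Dirichlet integral among periodic functions with $\nabla\chi_i=e_i$ on $B$. By symmetry, $(\nabla\chi_i,\nabla\chi_j)=\Lambda\delta_{ij}$.

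The number $\Lambda=\Lambda(r)$ depends continuously on $r$, as one sees by deforming the torus radially, and it is $O(r^2)$ as $r\to0$. If $l(y)$ is the length of the horizontal chord of $B$ at height $y$, then $\Lambda\ge\int l^2(1-l)^{-1}dy$, which tends to infinity as $r\to1/2$. So we can choose $r$ such that $\beta=2/(1+\Lambda)$.

The Laplacian of $\chi_i$ is a smooth neutral charge on $\partial B$. It therefore equals $\operatorname{div}p_i$ for a bounded field $p_i$ supported in $B$. Then $p_i-\nabla\chi_i$ is divergence free, and $\int p_i\cdot e_j=(p_i,\nabla\chi_j)=\Lambda\delta_{ij}$.

Let $U=B(0,R)\setminus\bigcup_j\overline{B(w_j,1/R)}$ with $R$ large. Let $\mathcal A$ consist of the discs of radius $r\delta$ centered at those points of $\delta\Z^2$ whose lattice cells lie in $U$. We claim that, as $\delta\to0$, the supremum in \eqref{pol} converges to
\begin{equation}\label{hom}
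\sup_{m\in L^2(U)}\big[2(E,m)-\|\Pi m\|^2-\Lambda^{-1}\|m\|^2\big]=(E,\mathcal T^{-1}E)_{L^2(U)},\qquad\mathcal T=\Lambda^{-1}+1_U\Pi1_U .
\end{equation}
For the lower bound, take $m\in C_c^\infty(U;\R^2)$ and $p=\Lambda^{-1}\sum_im_i(x)p_i(x/\delta)$. Then $(E,p)\to(E,m)$. Expanding the $p_i$ in Fourier series shows that $\|\Pi p\|^2\to\|\Pi m\|^2+\Lambda^{-1}\|m\|^2$.

For the upper bound, note that the supremum in \eqref{pol} is at most $\|\nabla\Theta\|^2$ for any $\Theta$ with $\nabla\Theta=E$ on $\mathcal A$, since then $(E,p)=(\nabla\Theta,\Pi p)$. The maximizer $m$ in \eqref{hom} satisfies $E=\Pi m+m/\Lambda$ on $U$, and the maximum is $\|\Pi m\|^2+\Lambda^{-1}\|m\|^2$. Approximate $m$ by $m'\in C_c^\infty(U;\R^2)$, write $\Pi m'=\nabla\psi$, and put $\Theta=\psi+\delta\Lambda^{-1}\sum_im_i'(x)\chi_i(x/\delta)$. Then
\[
\|\nabla\Theta\|^2\to\|\Pi m'\|^2+\Lambda^{-1}\|m'\|^2,\qquad\|\nabla\Theta-E\|_{L^2(\mathcal A)}\le C\|m-m'\|+O(\delta).
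\]
On each disc, $\nabla\Theta-E$ is a gradient. It extends to the gradient of a function supported in the surrounding cell, with norm increased by at most a factor $C(r)$. Subtracting these functions from $\Theta$, and letting $\delta\to0$ and then $m'\to m$, proves the claim.

\emph{Step 3: filling the plane.} We have shown that $|\Delta(S)|^2\exp((E,\mathcal T^{-1}E)/2\pi)$ is stable. Let $R\to\infty$. The restriction of $E_j$ to the annulus $1/R<|z-w_j|<R$ is a gradient field, and it differs from $1_UE_j$ by $O(R^{-1/2})$ in $L^2$. Hence $\mathcal TE_j=(1+\Lambda^{-1})E_j+O(R^{-1/2})$ in $L^2(U)$. Also $\|\mathcal T^{-1}\|\le\Lambda$ and $\|E_j\|^2_{L^2(U)}=O(\log R)$. For $i\ne j$, Green's formula therefore gives
\[
\frac1\pi(E_i,\mathcal T^{-1}E_j)=\frac\Lambda{\pi(1+\Lambda)}(E_i,E_j)_{L^2(U)}+o(1)=\frac{2\Lambda}{1+\Lambda}\log\frac R{|w_i-w_j|}+o(1).
\]
The terms with $i=j$ and the powers of $R$ are factors of the kind we discard. In the limit we obtain the family $|\Delta(S)|^{2-2\Lambda/(1+\Lambda)}=|\Delta(S)|^\beta$. This proves \eqref{stable}.
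\end{proof}

\end{document}
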